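# The $k$-point functions of high-dimensional percolation under the triangle condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study critical bond percolation on $\mathbb Z^d$, $d>6$, assuming only the triangle condition. We prove that the $k$-point function equals $V^{k-2}$ times the Aizenman–Newman tree sum, uniformly over all positions of the points. If $r$ is the smallest distance between two of the points, the relative error is $O(r^{-1})$ for $d=7$, $O(r^{-2}\log r)$ for $d=8$, and $O(r^{-2})$ for $d>8$. Earlier results gave first-order asymptotics and took the asymptotic $\tau(x)\sim\alpha|x|^{2-d}$ of the two-point function as an input. We derive this asymptotic from the triangle condition, with the same error term. No small parameter is needed.

## 1. Introduction

Consider Bernoulli bond percolation on $\mathbb Z^d$, where $x\sim y$ if $0<\|x-y\|_1\le L$. The range $L\geq 1$ is fixed, and $L=1$ is the nearest-neighbor model. At the critical probability $p_c$, put
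$$\tau_k(x_0,\dots,x_{k-1})=\mathbb P(x_0\leftrightarrow x_1,\dots,x_0\leftrightarrow x_{k-1}),\qquad \tau(x)=\tau_2(0,x).$$
Aizenman and Newman [AN] proposed the *triangle condition*
$$(\tau*\tau*\tau)(0)<\infty \tag{T}$$
as a criterion for mean-field behavior. They also proved that $\tau_k$ is at most
$$\mathcal T_k(x_0,\dots,x_{k-1})=\sum_{T\in\mathfrak T_k}\ \sum_{(z_v)_{v\in \mathrm{int}(T)}}\ \prod_{\{a,b\}\in E(T)}\tau(z_a-z_b).$$
Here $\mathfrak T_k$ is the set of trees with $k$ labeled leaves and all interior vertices of degree three, and leaf $i$ is placed at $x_i$. They conjectured [AN, (4.9)] that in high dimensions $\tau_k\sim V^{k-2}\mathcal T_k$ for a constant $V$.

Our main result derives a quantitative form of this conjecture from (T). For $r\ge1$, let
$$\varepsilon(r)=\begin{cases}r^{-1},&d=7,\\ r^{-2}\log(1+r),&d=8,\\ r^{-2},&d>8.\end{cases}$$

**Theorem 1.** *Let $d>6$ and assume (T). There is $V>0$ such that, for every $k\ge3$ and all distinct $x_0,\dots,x_{k-1}\in\mathbb Z^d$,*
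$$\left|\frac{\tau_k(x_0,\dots,x_{k-1})}{V^{k-2}\,\mathcal T_k(x_0,\dots,x_{k-1})}-1\right|\le C_k\,\varepsilon(r),\qquad r=\min_{i\ne j}|x_i-x_j|.$$
*The constant $C_k$ depends only on $k$, $d$ and $L$.*

The rate $\varepsilon(r)$ is the size of the first diagrams omitted from the tree sum. A merger of two vertices costs $r^{-2}$, and a loop costs $r^{6-d}$. We expect the rate to be optimal, but we do not prove a matching lower bound. We also do not verify (T) in any new case. It remains open for $L=1$ and $7\le d\le10$.

## 2. Results: the two-point function

The lines in $\mathcal T_k$ are described by our second theorem. Write $\langle x\rangle=(1+|x|^2)^{1/2}$.

**Theorem 2.** *Let $d>6$ and assume (T). There is a function $F$ with $F*\tau=\delta_0$ and $|F(x)|\le C\langle x\rangle^{4-2d}$, and there is $\alpha>0$ such that*
$$\tau(x)=\alpha\langle x\rangle^{2-d}\big(1+O(\varepsilon(\langle x\rangle))\big).$$

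For $d>6$ the bound $\tau(x)\le C\langle x\rangle^{2-d}$ implies (T). Hence (T), this bound, and the asymptotic $\tau(x)\sim\alpha|x|^{2-d}$ are equivalent. Results proved under the two-point estimate, such as the one-arm bound of Kozma and Nachmias [KN], therefore hold under (T).

### 2.1 Context and Related Work

Hara and Slade [HS] verified (T) by the lace expansion. The two-point asymptotic was then proved for large $L$ in [HHS], for $L=1$ and large $d$ in [H], and for $d\ge11$ in [FH]. Liu and Slade [LS] gave a simpler proof with power-law errors. All these arguments use a small parameter.

Chatterjee, Chinmay, Hanson and Sosoe [CCHS2] proved the Aizenman–Newman conjecture for points at comparable distances. They assume the two-point asymptotic and build on their construction of the incipient infinite cluster [CCHS1]. Blanc-Renaudie and Hutchcroft [BRH] allow arbitrary diverging distances. They assume either a small parameter, or the two-point asymptotic together with a mixing hypothesis. Both theorems are first-order statements. Both papers also describe the metric structure of the cluster, which we do not study.

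The closest work to Theorem 2 is by Blanc-Renaudie [BR]. Without a small parameter, he proves that the *pointwise* bound $\tau(x)\le C\langle x\rangle^{2-d}$ implies the asymptotic, and he obtains a small power-law error. A finite-size version of that bound suffices for his argument. The new features of Theorem 2 are the hypothesis (T), the bound on $F$, and the rate.

We borrow several ideas.

- Equation (3.6) below is the basic step of the expansion in [HS], and our diagram reductions are modeled on [HHS].
- Closing the pivotal edges at a branch point follows [CCHS2].
- Lemma 4.2 is a Doeblin argument with local modifications, related to the mixing arguments of [CCHS1] and [BR].
- Asymptotic differential equations for moments appear in Hutchcroft's work on long-range percolation [Hu].
- Duminil-Copin, Markar, Panis and Slade [DMPS] combine the second inequality in (3.2) with random walk estimates.
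- Lemma 3.3 is a form of the power counting of Weinberg and Hepp.

### 2.2 Overview of the proof

**Step 1: A Liouville theorem.** The probability of a connection avoiding a finite set satisfies linear equations. Under (T), the homogeneous equations have essentially one solution.

**Step 2: An a priori bound.** It follows that the normalized subcritical two-point function obeys an asymptotically closed differential equation in $p$. This yields $\tau(x)\le\langle x\rangle^{2-d+o(1)}$.

**Step 3: Inversion.** We expand only the long-range part of the interaction, which is small. What remains is a finite system of convolution equations. Step 1 shows that its symbol is injective, and Wiener's lemma inverts it. This proves Theorem 2.

**Step 4: Branch points.** We telescope the interaction between the three legs at a branch point and apply Step 3 to each leg. Power counting bounds the errors, and induction on $k$ gives Theorem 1.

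### 2.3 Organization of the paper

Section 3 contains the definitions and inequalities. Sections 4, 5 and 6 carry out Steps 2, 3 and 4. Section 7 proves Lemmas 4.2 and 3.3, using only Section 3 and the definitions in Section 4.1.

## 3. Definitions and Inequalities

We assume $d>6$ and (T) throughout. The parameter is $p=p_c$ unless stated otherwise, and always $p\ge p_c/2$. We write $\lesssim$ for inequality up to a constant, $B(x,R)=x+[-R,R]^d$, and $\hat a(\theta)=\sum_xa(x)e^{i\theta\cdot x}$. The cluster of $v$ is $\mathcal C(v)$, and $\chi(p)=\sum_x\tau_p(x)$.

### 3.1 Inequalities and Estimates

The Harris inequality gives
$$\tau_p(x+y)\ge p^{\|y\|_1}\tau_p(x).\tag{3.1}$$
Russo's formula and the BK inequality give, for $p<p'<p_c$,
$$0\le\partial_p\tau_p\lesssim\tau_p*\tau_p,\qquad \tau_{p'}\le\tau_p+C(p'-p)\,\tau_p*\tau_{p'}.\tag{3.2}$$
For the second bound, cut a $p'$-open path at its first $p$-closed edge. Under (T), critical clusters are almost surely finite [BA], and [AN] proves
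$$\partial_p\chi\asymp\chi^2,\qquad\chi(p)\asymp(p_c-p)^{-1}.\tag{3.3}$$
The kernel $\tau_p(x-y)=\sum_C\mathbb P(C\text{ is a cluster})1_C(x)1_C(y)$ is a sum of positive semidefinite kernels. Keeping only the singletons gives
$$\hat\tau_p\ge c>0\quad\text{almost everywhere, for } p\le p_c.\tag{3.4}$$

Let $\omega>0$ be a summable weight with $\omega(y)\lesssim\omega(x)$ whenever $|y|\ge|x|/2$. Let $\mathcal A_\omega$ be the convolution algebra with norm $\|a\|_\omega=\sup|a|/\omega$. We recall a standard form of Wiener's lemma.

**Lemma 3.1.** *If $a\in\mathcal A_\omega$ and $\hat a$ has no zero, then $a$ is invertible in $\mathcal A_\omega$.*

*Proof.* We have $\|a*b\|_\omega\lesssim\|a\|_1\|b\|_\omega+\|a\|_\omega\|b\|_1$. Applying this to convolution powers shows that the spectral radius of any $c\in\mathcal A_\omega$ is at most $\|c\|_1$. The classical Wiener lemma provides a finitely supported $b$ with $\|\delta_0-a*b\|_1<1$. The Neumann series for $a*b$ therefore converges in $\mathcal A_\omega$. ∎

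### 3.2 Connections avoiding an obstacle

A *state* is a pair $(v,A)$, with $A\subset\mathbb Z^d$ finite and $v\notin A$. Functions of states are set to zero when $v\in A$. A function has *frequency* $\theta$ if $f(v+z,A+z)=e^{i\theta\cdot z}f(v,A)$ for all $z$. Let $\mathbb P^A$ denote percolation with the vertices of $A$ deleted. For finite nonempty $S$, put
$$h_S(v,A)=\mathbb P^A(S\subset\mathcal C(v)),\qquad \tau_S(v)=h_S(v,\varnothing),\qquad h_x=h_{\{x\}}.$$

Write $v\Leftrightarrow S$ if $v\in S$ or there are two edge-disjoint open paths from $v$ to the set $S$. On $\{S\subset\mathcal C(v)\}$, a *common pivotal* is an open bond $(u,u')$, directed away from $v$, whose closure separates $v$ from all of $S$. By Menger's theorem there is none exactly when $v\Leftrightarrow S$. Let $u'$ be the head of the last common pivotal, or $u'=v$ if there is none. Then every vertex $a$ on a self-avoiding open path from $u'$ to a point of $S$ satisfies $a\Leftrightarrow S$.

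Let $E(v,u;A)$ be the event that $v\leftrightarrow u$, that this connection fails off $A$, and that $v\leftrightarrow y$ off $A$ for every pivotal $(y,y')$ of $v\leftrightarrow u$. On this event, $a\Leftrightarrow u$ for some $a\in A$. With $\beta=p/(1-p)$, define
$$Pf(v,A)=\beta\sum_{u\sim u'}\mathbb E^A\big[1_{v\Leftrightarrow u}\,f(u',A\cup\mathcal C(v))\big],$$
$$K^{A'}f(v,A)=\beta\sum_{u\sim u'}\mathbb E^{A'}\big[1_{E(v,u;A)}\,f(u',A'\cup\mathcal C(v))\big],\qquad K=K^\varnothing .$$
The function $f=h_S$ satisfies, for $v\notin A\cup A'$,
$$f(v,A)=Pf(v,A)+s(v,A),\tag{3.5}$$
$$f(v,A')-f(v,A\cup A')=K^{A'}f(v,A)+s^{A'}(v,A),\tag{3.6}$$
where
$$s(v,A)=\mathbb P^A(v\Leftrightarrow S,\ S\subset\mathcal C(v)),\qquad 0\le s^{A'}(v,A)\le\sum_{a\in A}\mathbb P(a\Leftrightarrow S,\ S\subset\mathcal C(v)).\tag{3.7}$$
For (3.5), close the first common pivotal, which produces the factor $\beta$, and condition on $\mathcal C(v)$. For (3.6), do the same with the first common pivotal $(u,u')$ for which $v\not\leftrightarrow u$ off $A$. The sources $s$ and $s^{A'}$ collect the outcomes with no such pivotal. The *homogeneous equations* are (3.5) and (3.6) with zero sources.

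Given $p'=p_c-\delta$, declare each open edge *strong* with probability $p'/p_c$, and *weak* otherwise. Write $v\rightsquigarrow u$ for connection by strong edges. Split $P=P_s+P_w$, where $P_s$ retains the transitions in which $v\rightsquigarrow u$ and the bond $(u,u')$ is strong. Decomposing at the pivotals gives
$$Qf(v,A):=\sum_{n\ge1}P_s^nf(v,A)=\frac{p'}{1-p_c}\sum_{u\sim u'}\mathbb E^A\big[1_{v\rightsquigarrow u}\,f(u',A\cup\mathcal C(v))\big].\tag{3.8}$$

### 3.3 Diagrams

Let $G(x)=\langle x\rangle^{2-d+\eta}$, where $\eta\in\{0,1/10\}$. Then $G*G\lesssim\langle\cdot\rangle^{4-d+2\eta}$, the function $G\cdot(G*G)$ is summable, and its convolution with $G$ is $O(G)$; see [HHS, Proposition 1.7].

A *diagram* is a finite multigraph with *terminals*, whose positions are fixed, and *free* vertices, whose positions are summed over. Each line $ab$ carries the factor $G(z_a-z_b)$.

When $\tau\lesssim G$, we bound probabilities by choosing edge-disjoint open paths, called a *witness*, and applying the BK inequality. To *attach* a vertex is to follow an open path from it until the path first meets the witness, and to subdivide a line there. Distinct vertices may share a position, so the new vertex always has degree three. We identify the two endpoints of a single bond, at the cost of a constant.

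**Lemma 3.2 (Removing a rung).** *We have*
$$\sum_{b,t}G(x-b)G(b-x')\,G(b-t)\,G(y-t)G(t-y')\lesssim G(x-x')G(y-y').$$
*Call the rung $bt$ $M$-short if $|b-t|\le M$ and each of $b,t$ lies within $M$ of an endpoint of its line. The other terms contribute $O(M^{-1/2})$ times the right side.*

*Proof.* If $b$ is closer to $x$ than to $x'$, then $G(b-x')\lesssim G(x-x')$, and likewise for $t$. What remains is a value of $G*G*G$. Finally, $\sup\big((G1_{|\cdot|>M})*G*G\big)\lesssim M^{6-d+3\eta}$. ∎

The same argument gives
$$\sum_zG(x-z)G(z-x')(G*G)(z-y)\lesssim G(x-x').\tag{3.9}$$

A connected diagram is *admissible* if every nonempty set of free vertices has at least three boundary lines. It is *degenerate* if some set of pairwise doubly connected vertices is joined to the terminals by four edge-disjoint paths, three of which end at distinct terminals. Trivial paths are allowed here. Let $T_k$ denote $\mathcal T_k$ with $\tau$ replaced by $\langle\cdot\rangle^{2-d}$.

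**Lemma 3.3 (Power counting).** *Let $\eta=0$. In (a)–(c), $H$ is admissible with $k\ge2$ terminals, and $r=\min_{i\neq j}\langle x_i-x_j\rangle$.*

*(a) The value of $H$ is $O(T_k)$.*

*(b) If $H$ is degenerate, its value is $O(\varepsilon(r)T_k)$.*

*(c) Suppose that a vertex set containing $a$ and $b$ always has at least five boundary lines when it contains no terminal, and at least three when it contains exactly one. Then the value of $H$ with the extra factor $\varepsilon(\langle z_a-z_b\rangle\wedge r)$ is $O(\varepsilon(r)T_k)$.*

*(d) Suppose a diagram with terminals $w_0,w_1,w_2$ becomes admissible when each $w_i$ is made free and joined by a line to a new terminal. Then its value is $O\big(G(w_0-w_1)G(w_1-w_2)G(w_2-w_0)\big)$.*

## 4. An a priori bound on the two-point function

**Proposition 4.1.** *For every $\eta>0$, $\tau(x)\lesssim\langle x\rangle^{2-d+\eta}$.*

### 4.1 Ratio limits

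For $p<p_c$, let $\hat h_\theta=\sum_xe^{i\theta\cdot x}h_x$ and $\chi^A_p(v)=\hat h_0(v,A)$. The BK inequality gives
$$|\hat h_\theta(v,A')-\hat h_\theta(v,A\cup A')|\le\chi(p)\sum_{a\in A}\tau(v-a).\tag{4.1}$$
If $p_n\uparrow p_c$ and $\theta_n\to\theta$, then $\hat h_{\theta_n}/\chi$ converges at every state along a subsequence. The limit $f$ has frequency $\theta$ and satisfies $f=Pf$ at $p_c$. Indeed, the source in (3.5) sums to at most $\sum\tau^2<\infty$, and the sum over $u$ in $P$ is dominated by $\tau(u-v)^2$. Moreover, the law of $\mathcal C(v)$ converges in total variation, since critical clusters are finite.

We write $e$ for any such limit with $\theta_n=0$. Thus $0\le e\le1$ and $e(v,\varnothing)=1$.

**Lemma 4.2 (Liouville property).** *Let $w\ge\tau$ be an even function with $\sum w\cdot(\tau*\tau)<\infty$, and put $W(v,A)=\sum_{a\in A}w(v-a)$. Suppose $f$ has frequency $\theta\in(-\pi,\pi]^d$ and*
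$$f=Pf,\qquad|f|\lesssim e,\qquad|f(v,A')-f(v,A\cup A')|\lesssim W(v,A).$$
*Then $f=0$ if $\theta\ne0$, and $f=f(0,\varnothing)\,e$ if $\theta=0$.*

We now use $t=\log\chi(p)$ as the parameter and set $\rho_t=\tau_p/\chi(p)$. By (3.4), $0\le\hat\rho_t\le1$.

**Lemma 4.3.** *As $t\to\infty$, uniformly in $\theta$ and in $s$ in compact subsets of $[0,\infty)$,*
$$\hat\rho_{t+s}=\frac{\hat\rho_t}{\hat\rho_t+e^s(1-\hat\rho_t)}+o(1)\le\frac1{1+e^s(1-\hat\rho_t)}+o(1).\tag{4.2}$$
*Also, $\hat\rho_t\to0$ uniformly away from $\theta=0$.*

*Proof.* Apply Lemma 4.2 with $w=\tau$ to subsequential limits. This proves the last claim. It also shows that, for each fixed state,
$$\sup_\theta|e^{-i\theta\cdot v}\hat h_\theta(v,A)-\hat\rho_t(\theta)\chi_p^A(v)|=o(\chi).\tag{4.3}$$
For $y\sim0$, put
$$H_y(\theta,\theta')=\sum_{x,x'}e^{i\theta\cdot x+i\theta'\cdot(x'-y)}\,\mathbb P_p(0\leftrightarrow x,\ y\leftrightarrow x',\ 0\not\leftrightarrow y)=\mathbb E_p\Big[\sum_{x\in\mathcal C(0)}e^{i\theta\cdot x-i\theta'\cdot y}\,\hat h_{\theta'}(y,\mathcal C(0))\Big].$$
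Replace the obstacle $\mathcal C(0)$ by $\mathcal C(0)\cap B(0,R)$. By (4.1) and the tree-graph bound, the error is at most
$$\chi^2\sum_{b\notin B(0,R)}(\tau*\tau)(b)\,\tau(b-y).$$
By (T), this is an arbitrarily small multiple of $\chi^2$ when $R$ is large. The truncated obstacle takes finitely many values, so (4.3) gives
$$H_y(\theta,\theta')=\hat\rho_t(\theta')H_y(\theta,0)+o(\chi^2).$$
Exchanging the roles of the two clusters gives $H_y(\theta,0)=\hat\rho_t(\theta)H_y(0,0)+o(\chi^2)$. By Russo's formula,
$$\partial_p\hat\tau_p(\theta)=\frac1{1-p}\sum_{y\sim0}e^{i\theta\cdot y}H_y(-\theta,\theta)=\hat\rho_t(\theta)^2\,\partial_p\chi+o(\chi^2).$$
Here we used that $\hat\rho_t(\theta)|1-e^{i\theta\cdot y}|\to0$ uniformly. By (3.3), this says $\partial_t\hat\rho_t=\hat\rho_t^2-\hat\rho_t+o(1)$. Gronwall's inequality gives (4.2). ∎

### 4.2 Moments

Put $\xi(t)^2=\sum_x|x|^2\rho_t(x)$ and $\xi_N(t)^N=\sum_x\langle x\rangle^N\rho_t(x)$. These are finite, by exponential decay below $p_c$.

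**Lemma 4.4.** *For each $N$, $\xi_N\lesssim\xi$. For each $s\geq0$, $\xi(t+s)^2/\xi(t)^2\to e^s$. In particular, $\xi(t)=e^{t/2+o(t)}$.*

*Proof.* By (3.2) and (3.3), $\partial_t\rho_t\lesssim\rho_t*\rho_t$. Use $(a+b)^N\le a^N+b^N+2^N(a^{N-1}b+ab^{N-1})$ to obtain
$$\partial_t\xi_N\le\frac{C_1}{N}\xi_N+C_N\xi_1,\tag{4.4}$$
where $C_1$ does not depend on $N$. It suffices to treat $N\ge\max\{16C_1,4\}$.

For large $t$, define $\ell(t)$ by $1/\ell(t)=\min\{|\theta|:\hat\rho_t(\theta)\le1/2\}$. Then $\ell\lesssim\xi$. Let $s_0=\log16$. The inequality $1-\hat\rho_t(\theta/2)\ge(1-\hat\rho_t(\theta))/4$ and (4.2) give, for large $t$,
$$\ell(t+s_0)\ge2\ell(t).\tag{4.5}$$

Fix a large $s$. For $t$ large, $t'\in[t,t+s_0]$ and $|\theta|<1/\ell(t+s)$, (4.2) forces $1-\hat\rho_{t'}(\theta)\lesssim e^{-s}$. Averaging over these $\theta$ shows that $\rho_{t'}$ gives mass $O(e^{-s})$ to $\{|x|>\ell(t+s)\}$. By Cauchy–Schwarz,
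$$\xi_1(t')\lesssim\ell(t+s)+e^{-s/2}\xi_N(t'),$$
with a constant independent of $s$. For $s$ large enough, (4.4) becomes $\partial_{t'}\xi_N\le\xi_N/8+C\ell(t+s)$. Hence
$$\xi_N(t+s_0)\le\sqrt2\,\xi_N(t)+C\ell(t+s).$$
Together with (4.5), this shows that $\xi_N(t)/\ell(t+s)$ is bounded. Also $\xi_N(t+s)\lesssim\xi_N(t)$ by (4.4). Thus $\xi_N\lesssim\ell\lesssim\xi$.

Lattice symmetry now gives
$$1-\hat\rho_t(\theta)=\xi(t)^2|\theta|^2/(2d)+O(\xi(t)^4|\theta|^4).\tag{4.6}$$
Insert (4.6) on both sides of the equality in (4.2), with $|\theta|=a/\xi(t)$. Let $t\to\infty$ and then $a\to0$. This proves the second claim. ∎

### 4.3 Proof of Proposition 4.1

Let $S(t)=\xi(t)^d\|\rho_t^{*d}\|_\infty$. If $n$ vectors sum to $x$, one of them has length at least $|x|/n$. Lemma 4.4 therefore gives, for fixed $n>d$ and any $N$,
$$\rho_t^{*n}(x)\lesssim S(t)\,\xi(t)^{-d}\langle x/\xi(t)\rangle^{-N}.\tag{4.7}$$

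We claim that $S(t)\le e^{o(t)}$. Fix $s$ and write $\rho=\rho_t$, $\rho'=\rho_{t+s}$ and $\xi=\xi(t)$. The constants in the proof of this claim do not depend on $s$. By (3.2) and (3.3), $\rho'\lesssim e^{-s}\rho+\rho*\rho'$. Iterating,
$$\rho'\lesssim e^{-s}\sum_{j=1}^{d+1}\rho^{*j}+\rho^{*(d+1)}*\rho'.$$
Thus $\rho'^{*d}$ is bounded by finitely many terms $Ce^{-(d-i)s}\rho^{*n}*\rho'^{*i}$, with $0\le i\le d$ and $n\ge d$. Moreover $n>d$ when $i\ge1$.

The terms with $i=0$ are $O(e^{-ds}S(t)\xi^{-d})$. For $i\ge1$, use (4.7), Esseen's concentration inequality, (4.2) and (4.6):
$$\|\rho^{*n}*\rho'^{*i}\|_\infty\lesssim\frac{S(t)}{\xi^{d}}\sup_y\rho'^{*i}(B(y,\xi))\lesssim\frac{S(t)}{\xi^{d}}\Big(\int_{|a|\le1}\frac{da}{(1+e^s|a|^2)^{i}}+o(1)\Big).$$
For $t\ge t_0(s)$, every term is therefore $O(e^{-ds/2}S(t)\xi^{-d})$. Since $\xi(t+s)\sim e^{s/2}\xi$, we get $S(t+s)\le CS(t)$ with $C$ independent of $s$. As $s$ is arbitrary, the claim follows.

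Take $n=d+1$, $p_0=p_c/2$ and $\delta=p_c-q$. By (4.7), for every $\zeta>0$ and every $N$,
$$\tau_q^{*n}(x)\lesssim\delta^{-n+d/2-\zeta}\langle\delta^{1/2+\zeta}x\rangle^{-N}.$$
Integrating $\partial_p\tau_p^{*j}\lesssim\tau_p^{*(j+1)}$ repeatedly gives
$$\tau(x)\lesssim\sum_{j<n}\tau_{p_0}^{*j}(x)+\int_{p_0}^{p_c}(p_c-q)^{n-2}\tau_q^{*n}(x)\,dq .$$
The first sum decays exponentially. The integral is $O(\langle x\rangle^{-(d-2-2\zeta)/(1+2\zeta)})$. Letting $\zeta$ be small proves the proposition. ∎

## 5. Two-point function scaling

In this section we assume $\tau\lesssim G$. Proposition 4.1 provides this for $\eta=1/10$, and Section 5.4 will then establish it for $\eta=0$. Put $W(v,A)=\sum_{a\in A}G(v-a)$. Call $f$ *tempered* if $|f|\lesssim1+W$.

### 5.1 Tempered solutions

**Lemma 5.1.** *(a) A tempered solution $f$ of the homogeneous equations with frequency $\theta$ vanishes if $\theta\ne0$ or $f(0,\varnothing)=0$.*

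*(b) No tempered $f$ satisfies $f=Pf+s_*$, where $s_*(v,A)=\sum_x\mathbb P^A(v\Leftrightarrow x)$.*

*Proof.* We first show that
$$P_w(1+W)\lesssim\delta(1+W),\qquad Q(1+W)(v,A)\lesssim\chi^A_{p'}(v)+|A|.\tag{5.1}$$
In $P_w$, either the final bond is weak, or one of two disjoint paths from $v$ to $u$ contains a weak edge. This has weight $O(\delta\, G\cdot(G*G))(u-v)$. That weight is summable, and its convolution with $G$ is $O(\delta G)$. The factor $W(u',\mathcal C(v))$ is handled by attaching a vertex to the witness, which costs a constant by (3.9).

For $Q$, attach this vertex to a strong path from $v$ to $u$. The part of the path before the meeting point sums to $\chi^A_{p'}(v)$, and the rest sums to a triangle. The factor $W(u',A)$ contributes $O(|A|)$. This proves (5.1).

By (5.1), $P_s^nf\to0$ for tempered $f$. So $f=Pf+s$ implies
$$f=\sum_{n\ge0}P_s^n(P_wf+s).$$

In (a), this gives $|f(v,A)|\lesssim\delta\chi^A_{p'}(v)+O_{v,A}(\delta)$. Let $\delta\to0$ along the sequence defining $e$. By (3.3), $|f|\lesssim e$. In particular $f$ is bounded, so (3.6) gives
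$$|f(v,A')-f(v,A\cup A')|\lesssim\sum_{a\in A}\sum_u\mathbb P(v\leftrightarrow u,\ a\Leftrightarrow u)\lesssim W(v,A).$$
Now apply Lemma 4.2, with $w$ a multiple of $G$.

In (b), decomposing at the pivotals gives $\sum_nP_s^ns_*(0,\varnothing)\ge\chi(p')$. The terms containing $P_wf$ sum to $O(1)$. Letting $\delta\to0$ gives a contradiction. ∎

### 5.2 Ladder lemmas

Define
$$\Phi_{xy}(v,a)=\sum_tG(v-t)G(t-a)\big[G(t-x)G(a-y)+G(t-y)G(a-x)\big],$$
$$\Psi_{xy}(v,A)=G(v-x)G(v-y)+\sum_{a\in A}\Phi_{xy}(v,a).$$
The convolution bounds in Section 3.3 give $\sum_x\Psi_{xx}\asymp1+W$.

For a symmetric $\mu\ge0$, put $\Psi_\mu=\sum_{x,y}\mu(x,y)\Psi_{xy}$ and
$$\mathfrak F(u,z)=\sum_{x,y}G(u-x)G(z-y)\mu(x,y).$$
Call $g$ *$\mu$-controlled* if, for some $\vartheta\ge0$,
$$|g(v,A)|\lesssim\mathfrak F(v,v)+\sum_{a\in A}\vartheta(v,a),\qquad\sum_aG(z-a)\vartheta(v,a)\lesssim\mathfrak F(v,z).$$

**Lemma 5.2.** *(a) $\Psi_\mu$ is $\mu$-controlled, and $\sum_w\Psi_{ww}\,\mathfrak F(w,w)\lesssim\Psi_\mu$. Also $\sum_wG(v-w)^2\mathfrak F(w,w)\lesssim\mathfrak F(v,v)$.*

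*(b) If $g$ is $\mu$-controlled, then $K|g|\lesssim\Psi_\mu$.*

*(c) If $g$ is $\mu$-controlled and $A,A'$ are fixed, then $g$, $Pg$ and $K^{v+A'}g$ are $O(\mathfrak F(v,v))$ at $(v,v+A)$.*

*Proof.* Each claim in (a) is one application of Lemma 3.2. For the last two, the rung has length zero.

For (b), the event $\{v\leftrightarrow u,\ a\Leftrightarrow u\}$ has a witness with the four lines $vt,ta,tu,au$. Attach a vertex $b\in\mathcal C(v)$ at a point $z$. Summing $\vartheta(u',b)$ over $b$ replaces the line $zb$ by lines $ux$ and $zy$, weighted by $\mu(x,y)$. The term $\mathfrak F(u',u')$ is the case $z=u$. If $z$ lies on $tu$ or $au$, remove the rung $zu$. Otherwise remove the rung $tu$. In all four cases the result is a term of $\Phi_{xy}(v,a)$.

For (c), an obstacle vertex $b$ at bounded distance from $v$ satisfies $\vartheta(u,b)\lesssim\mathfrak F(u,v)$. So it may be treated as attached at $z=v$. The bound on $g$ follows, and so does the bound on $K^{v+A'}g$, by the argument for (b). Finally,
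$$|Pg(v,v+A)|\lesssim\sum_{u,z}G(v-u)G(v-z)G(z-u)\mathfrak F(u,z),$$
and we remove the rung $zu$. ∎

Split $K=K_0+K_1$, where $K_1$ retains the outcomes with $\mathcal C(v)\subset B(v,R)$.

**Lemma 5.3.** *For $R$ large enough, $\sum_{n\ge0}K_0^n\Psi_{xy}\lesssim\Psi_{xy}$, uniformly in $x,y$.*

*Proof.* Let $\kappa(v,a;u,b)$ be the sum of the four six-line diagrams in the proof of Lemma 5.2(b), with $t$ and $z$ summed out. Put
$$\kappa_R(v,a;u',b)=\beta\sum_{u:\,u\sim u'}\mathbb P\big(v\leftrightarrow u,\ a\Leftrightarrow u,\ v\leftrightarrow b,\ \mathcal C(v)\not\subset B(v,R)\big).$$
We regard both as operators on functions of two vertices. Since $\mathcal C(v)$ contains a neighbor of $u'$, we have $\Psi_{xy}(u',\mathcal C(v))\lesssim\sum_{b\in\mathcal C(v)}\Phi_{xy}(u',b)$. Hence
$$K_0^5\Psi_{xy}(v,A)\lesssim\sum_{a\in A}\kappa_R^5\Phi_{xy}(v,a).$$
Removing the rung inside $\Phi_{xy}$, and then one more rung as in Lemma 5.2(b), gives $\kappa\Phi_{xy}\lesssim\Phi_{xy}$.

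Let $\kappa_{>M}$ be the part of $\kappa$ in which some line is longer than $M$. If one of $a,u',b$ is farther than $6M$ from $v$, then $\kappa=\kappa_{>M}$. Otherwise $\kappa\ge c(M)$, while $\kappa_R\to0$ as $R\to\infty$. So for fixed $M$,
$$\kappa_R\lesssim\kappa_{>M}+o_R(1)\kappa .$$

Each term of $\kappa_{>M}^5\Phi_{xy}$ has at least five lines longer than $M$. Ten rung removals reduce it to $\Phi_{xy}$, which has only four lines. Removing an $M'/2$-short rung turns a placement with five lines longer than $M'$ into one with five lines longer than $M'/2$. Therefore one of the ten rungs is not $2^{-10}M$-short. By Lemma 3.2, $\kappa_{>M}^5\Phi_{xy}\lesssim M^{-1/2}\Phi_{xy}$.

Choosing $M$ and then $R$ large gives $K_0^5\Psi_{xy}\le\frac12\Psi_{xy}$. Since also $K_0\Psi_{xy}\lesssim\Psi_{xy}$, the series converges. ∎

### 5.3 Removing an obstacle

An *$S$-fork* is a diagram built as follows. Start with lines $ux$ and $zx'$, where $x,x'\in S$ may coincide. Optionally join these lines by a rung. Then attach the remaining points of $S$ one at a time.

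Let $\mathfrak F_S(u,z)$ be the sum of all $S$-forks, and let $\mu_S$ be the corresponding weight. For $S=\{x\}$ we may take $\mu_S=\delta_{(x,x)}$, by Lemma 3.2. For larger $S$ we only use $\eta=0$, and then $\mathfrak F_S$ is finite by Lemma 3.3(a).

The sources in (3.7) are $\mu_S$-controlled. For $s^{A'}$, take two edge-disjoint paths from $a$ to $S$, and attach $v$ and then the rest of $S$. Adding a line $za$ produces a fork. For $s$, the same construction gives a fork with $u=z=v$.

**Proposition 5.4.** *There is a real kernel $\Pi(v,A;w)$, invariant under translations and under $x\mapsto-x$, with $\Pi(v,\varnothing;w)=1_{v=w}$ and $|\Pi(\cdot\,;w)|\lesssim\Psi_{ww}$, such that*
$$\Big|h_S(v,A)-\sum_w\Pi(v,A;w)\,\tau_S(w)\Big|\lesssim s^\varnothing(v,A)+\Psi_{\mu_S}(v,A).$$
*In particular, the left side is $\mu_S$-controlled.*

*Proof.* Let $f=h_S$ and $\mathcal A=\mathcal A_{G^2}$. Let $\phi(v)$ be the finite vector with entries $\phi_A(v)=f(v,v+A)$, for $A\subset B(0,2R+L)\setminus\{0\}$. The quantity $f(v,\varnothing)-K_1f(v,A)$ is a linear function of $\phi$, with bounded coefficients and finite range.

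By Lemma 5.3, $K_0^nf\to0$. So (3.6) with $A'=\varnothing$ can be solved by a Neumann series:
$$f(v,A)=\sum_wD(v,A;w)\cdot\phi(w)-g(v,A),\qquad g=\sum_{n\ge0}(-K_0)^ns^\varnothing.\tag{5.2}$$
The kernel $D$ is translation invariant and does not depend on $S$. By Lemmas 5.2 and 5.3,
$$|D(\cdot\,;w)|\lesssim\Psi_{ww},\qquad|g|\lesssim s^\varnothing+\Psi_{\mu_S}.$$

Substitute (5.2) into (3.5), into (3.6), and into the definition of $\phi$, using all obstacles of the form $v+A$ and $v+A'$. By Lemma 5.2(c), we obtain countably many scalar equations
$$M_j*\phi=\sigma_j,\qquad|\sigma_j(v)|\le C_j\mathfrak F_S(v,v).$$
Each $M_j$ is a row vector over $\mathcal A$ that does not depend on $S$.

Suppose a plane wave $\phi(v)=e^{i\theta\cdot v}\phi(0)$ satisfies $M_j*\phi=0$ for every $j$, and that $\phi_\varnothing=0$. Then $D\phi$ is a tempered solution of the homogeneous equations, and its local values are $\phi$. By Lemma 5.1(a), $\phi=0$.

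So at every $\theta$, the rows $\hat M_j(\theta)$ together with the coordinate $\phi_\varnothing$ have trivial common kernel. By compactness of the torus, finitely many of these rows form a matrix $M$ whose symbol is injective everywhere. By Lemma 3.1 applied to $\det(M^*M)$, the left inverse $(M^*M)^{-1}M^*$ has entries in $\mathcal A$. As $\phi$ is bounded and $\phi_\varnothing=\tau_S$, we conclude that
$$\phi=\pi*\tau_S+O(\mathfrak F_S(v,v)),$$
where $\pi$ has entries in $\mathcal A$ and does not depend on $S$.

Insert this in (5.2), put $\Pi=D\pi$, and use Lemma 5.2(a). The estimate is preserved if we average $\Pi$ with its reflection, and if we redefine $\Pi$ at $A=\varnothing$ as stated. ∎

### 5.4 Proof of Theorem 2

**The inverse of $\tau$.** Write $h_x(v,A)=\sum_w\Pi(v,A;w)\tau(w-x)+R_x(v,A)$, so that $|R_x|\lesssim\Psi_{xx}$. Substitute this into (3.5) and (3.6). By Lemma 5.2(c), each choice of obstacles gives an equation
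$$a*\tau=b,\qquad a,b\in\mathcal A.$$
Since $\tau\in\ell^2$, we have $\hat a\hat\tau=\hat b$ almost everywhere. We claim that for each $\theta$, one of these equations has $\hat b(\theta)\ne0$.

Let $\theta\ne0$. The function $\sum_w\Pi(v,A;w)e^{-i\theta\cdot w}$ is tempered and nonzero. By Lemma 5.1(a) it violates some homogeneous equation, so $\hat a(\theta)\ne0$ for that equation. Thus $\hat\tau$ is continuous near $\theta$, and $\hat b(\theta)\ne0$ by (3.4).

Let $\theta=0$. If $\hat b(0)=0$ for all the equations coming from (3.5), then the tempered function $f=\sum_xR_x$ satisfies $f=Pf+s_*$. This contradicts Lemma 5.1(b), and the claim follows.

Choose finitely many equations with $\sum_j|\hat b_j|^2>0$ everywhere, and define
$$\hat F=\sum_j\overline{\hat b_j}\,\hat a_j\Big/\sum_j|\hat b_j|^2 .$$
Then $F\in\mathcal A$ by Lemma 3.1, and $F*\tau=\delta_0$. The function $F$ has the lattice symmetries, and $\hat F>0$ away from $0$. Also $\hat F(0)=0$, since otherwise $\tau$ would be summable.

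**The asymptotic.** Let $g(x)=\langle x\rangle^{2-d}=c\int_0^\infty t^{d/2-2}e^{-t-t|x|^2}dt$. By Poisson summation, $\hat g$ is positive, continuous away from $0$, and comparable to $|\theta|^{-2}$.

Let $a\in\ell^1$ have the lattice symmetries. Expand $g(x-y)$ to fourth order for $|y|\le|x|/2$. The odd terms cancel. The quadratic term involves only $\Delta g=O(\langle x\rangle^{-d-2})$. Hence
$$|a*g(x)-\hat a(0)g(x)|\lesssim\sum_{|y|>|x|/2}|a(y)|\big(g(x)+g(x-y)\big)+\langle x\rangle^{-d-2}\sum_{|y|\le|x|/2}\langle y\rangle^4|a(y)|.\tag{5.3}$$

Set $\tilde\varepsilon(r)=r^{-3/4}$ if $\eta=1/10$, and $\tilde\varepsilon=\varepsilon$ if $\eta=0$. Put $\omega(x)=\langle x\rangle^{-d}\tilde\varepsilon(\langle x\rangle)$. Taking $a=F$ in (5.3) shows that $E=F*g$ lies in $\mathcal A_\omega$. Away from $0$, $\hat E=\hat F\hat g>0$.

Suppose $\hat E(0)=0$. Then $\hat E(\theta)\lesssim|\theta|^{1/2}$, so $\hat\tau=\hat g/\hat E\gtrsim|\theta|^{-5/2}$. This gives $\sum_x\tau(x)e^{-|x|^2/n^2}\gtrsim n^{5/2}$, contradicting $\tau\lesssim G$.

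Thus $E$ has an inverse $E^{-1}\in\mathcal A_\omega$, and $\tau=E^{-1}*g$. Taking $a=E^{-1}$ in (5.3) gives
$$\tau=\alpha g\,\big(1+O(\tilde\varepsilon)\big),\qquad\alpha=1/\hat E(0)>0.$$
The case $\eta=1/10$ shows that $\tau\lesssim\langle\cdot\rangle^{2-d}$. We may therefore repeat this section with $\eta=0$, which proves the theorem. ∎

## 6. $k$-point convergence

From now on $\eta=0$. By Theorem 2, $\tau\asymp G$ and $\mathcal T_k\asymp T_k$. The main step is the following recursion.

**Proposition 6.1.** *There is a kernel $\Gamma$, independent of $k$ and invariant under translations and under $w\mapsto-w$, with*
$$|\Gamma(w_0,w_1,w_2)|\lesssim G(w_0-w_1)G(w_1-w_2)G(w_2-w_0),\tag{6.1}$$
*such that, for distinct $x_0,\dots,x_{k-1}$ and $k\geq3$,*
$$\tau_k=\sum_{\{S_1,S_2\}}\ \sum_{w_0,w_1,w_2}\Gamma(w_0,w_1,w_2)\prod_{i=0}^2\tau_{S_i}(w_i)+O(\varepsilon(r)T_k).$$
*Here $S_0=\{x_0\}$. The outer sum runs over partitions of the other points into two nonempty sets, each partition taken in one fixed order.*

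We prove this in Sections 6.1–6.3.

### 6.1 The first branch point

Suppose the $x_i$ are connected. Contracting the doubly connected components of their cluster gives a tree. Consider the subtree spanned by the $x_i$. Follow it from $x_0$ to the first component $Z_0$ at which it branches or which contains another $x_i$.

Call the outcome *regular* if $Z_0$ contains no $x_i$ and exactly three bridges $(y_i,y_i')$ of the subtree leave it. These bridges split the points into $S_0,S_1,S_2$. Irregular outcomes are treated at the end of Section 6.3.

Close the three bridges and reveal the four resulting clusters in turn. The probability of a regular outcome with a given partition is
$$\beta^3\sum_{y_i\sim y_i'}\mathbb E\big[1_{y_0\Leftrightarrow y_1\Leftrightarrow y_2}\,\Theta\big].\tag{6.2}$$
The expectation is over four independent configurations: the *core* and the *legs* $0,1,2$, in this order. The double connections occur in the core, where $C$ denotes the cluster of $y_0$. Inductively, $C_i$ is the cluster of $y_i'$ in leg $i$ after deleting $C$ and the $C_j$ with $j<i$. Finally, $\Theta$ is the indicator that $S_i\subset C_i$ for each $i$.

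### 6.2 Telescoping

We may assume that $y_i'$ is connected to all of $S_i$ in leg $i$, before any deletion. Let $(u_n,u_n')$, $1\le n\le N_i$, be the common pivotals of this connection. We define graphs $\mathcal L_i^n$ with *targets* $O_i$:

- for $n=0$, the graph and the target are empty;
- for $1\le n\le N_i$, the graph is the cluster of $y_i'$ after closing the $n$th pivotal, and $O_i=\{u_n\}$;
- for $n=N_i+1$, the graph is the whole cluster and $O_i=S_i$. We then call the leg *complete*.

For $\mathbf n=(n_0,n_1,n_2)$, define $\Theta(\mathbf n)$ like $\Theta$, using the graphs $\mathcal L_i=\mathcal L_i^{n_i}$ and their targets. Let $\nabla_i$ be the backward difference in $n_i$, acting as the identity when $n_i=0$. Put $\nabla=\nabla_0\nabla_1\nabla_2$. Then
$$\Theta=\sum_{\mathbf n}\nabla\Theta(\mathbf n),\qquad|\nabla\Theta|\le8.\tag{6.3}$$

For $n_i\ge1$, let $D_i$ be the vertex set of $\mathcal L_i^{n_i}\setminus\mathcal L_i^{n_i-1}$. Let $\Sigma_i\subset D_i$ be the set of vertices $s$ with $s\Leftrightarrow O_i$ in $\mathcal L_i$. Let $\mathcal B_2$ be the union of the self-avoiding paths in $\mathcal L_2$ from $y_2'$ to points of $O_2$. Let $\mathcal B_1$ be the union of the self-avoiding paths in $\mathcal L_1$ from $y_1'$ to points of $O_1\cup\mathcal B_2$.

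**Lemma 6.2.** *If $\nabla\Theta(\mathbf n)\ne0$, then every leg $i$ with $n_i\ge1$ satisfies one of the following:*

*(a) $\Sigma_i$ meets $C$, or meets $\mathcal L_j$ for some $j<i$;*

*(b) $D_i$ meets $\mathcal B_j$ for some $j>i$.*

*Proof.* Suppose both fail. They still fail when the other indices are decreased, since all the sets involved shrink.

Beyond the previous pivotal, every self-avoiding path to $O_i$ stays in $\Sigma_i$. Since (a) fails, the condition on leg $i$ is the same at levels $n_i$ and $n_i-1$. When that condition holds, the two versions of $C_i$ differ only within $D_i$.

Since (b) fails, this difference does not affect the later conditions. Indeed, the condition on leg $2$ depends only on which vertices of $\mathcal B_2$ are deleted. The condition on leg $1$ and the set $C_1\cap\mathcal B_2$ depend only on which vertices of $\mathcal B_1$ are deleted. Hence $\nabla_i\Theta=0$ at all the indices involved in $\nabla\Theta(\mathbf n)$. ∎

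Insert (6.3) in (6.2). For a leg with $1\le n_i\le N_i$, sum over the pivotal $(u,u')$ instead of over $n_i$. Close this pivotal and condition on $\mathcal L_i$. The rest of the leg contributes the factor $\beta h_{S_i}(u',\mathcal L_i)$. A leg with $n_i=0$ contributes $h_{S_i}(y_i',\varnothing)$.

Consider the terms with no complete leg, and replace each factor $h_{S_i}$ by $\sum_{w_i}\Pi(\cdot\,;w_i)\tau_{S_i}(w_i)$. We define $\Gamma(w_0,w_1,w_2)$ as the resulting coefficient of $\prod_i\tau_{S_i}(w_i)$. In these terms $\nabla\Theta$ depends only on $C$, the $y_i'$, the $\mathcal L_i$ and their targets. So $\Gamma$ does not depend on the sets $S_i$, and it has the stated invariances.

In every remaining term, either some leg is complete, or some leg with $n_i\ge1$ carries the error from Proposition 5.4. Each other leg is complete, carries such an error, or carries a factor $h_{S_i}\le\tau_{S_i}$.

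### 6.3 Diagrammatic bounds

**Contacts.** For each leg with $n_i\ge1$, choose a *contact* using Lemma 6.2.

In case (a), the contact is a vertex $s_i\in\Sigma_i$ that lies in an earlier configuration. In case (b), it is a vertex $c\in D_i\cap\mathcal B_j$. We then let $s_i$ be the last vertex of $\Sigma_i$ on a self-avoiding path from $y_i'$ to $c$. If $c$ belongs to $\mathcal B_1$ because of a path ending at $c'\in\mathcal B_2$, we also declare $c'$ a contact between legs $1$ and $2$.

There are at most four contacts. Each is shared by an earlier and a later configuration.

**The witness.** In the core, take two edge-disjoint paths from $y_0$ to $y_1$, and attach $y_2$ by two edge-disjoint paths. Call this 2-edge-connected graph $Z$. Then attach the contacts shared with the core. In each leg with $n_i\ge1$, proceed as follows.

1. Take two edge-disjoint paths from $s_i$ to $O_i$, and attach $y_i'$ along a self-avoiding path to $O_i$.
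2. In case (b), add the path from $s_i$ to $c$. It runs through $D_i\setminus\Sigma_i$, so it uses new edges.
3. If the leg is complete, attach the remaining points of $S_i$. Then attach every other contact for which this leg is the earlier configuration.
4. Attach by two edge-disjoint paths every contact, other than $s_i$, for which this leg is the later configuration. This is possible because such a contact lies on a self-avoiding path between two points of the witness.

A leg that is not complete ends with a *continuation*, which starts at $u$, or at $y_i$ if $n_i=0$. There are three kinds.

- A factor $\tau_{S_i}$ gives a tree diagram.
- An error factor is $\mu_{S_i}$-controlled. Attach the obstacle vertex at a point $z$ in leg $i$ and sum over it. This gives an $S_i$-fork with inputs $u$ and $z$.
- A factor $|\Pi|$ gives, in the same way, lines $uw_i$ and $zw_i$. If $n_i=0$, then $w_i$ is identified with $y_i$. In view of Lemma 3.3(d), we make $w_i$ free and join it to a new terminal.

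By BK and independence, each term is bounded by finitely many diagrams of this form.

**Admissibility.** Call the $y_i$, the $s_i$ and the contacts *marked*. We claim that each marked vertex has three edge-disjoint paths to the union of $Z$ and the terminals.

Identify that union to a single root. The legs with index at least $j$, with their continuations, then give every vertex of their witnesses two edge-disjoint paths to the root. This holds after step 1, and every later step adds a path whose two ends are already present. So a contact has two such paths in its later configuration and those after it. It has a third path, leading to $Z$, in its earlier configuration. In case (b), $s_i$ has two paths from step 1 and a third through $c$. The claim is trivial for $y_i$.

Let $U$ be a nonempty set of free vertices. Suppose first that $U$ contains a marked vertex.

- If $U\cap Z=\varnothing$, the three paths just found leave $U$.
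- If $Z\subset U$, each of the three legs contains a boundary line.
- Otherwise, two lines of $Z$ leave $U$. So does a path from the marked vertex to a terminal that avoids the lines of $Z$.

Now suppose that $U$ contains no marked vertex. The unmarked free vertices of the witness have degree three. They span a forest, since each path after the initial ones starts at a marked vertex or a terminal, and the initial cycles pass through marked vertices. Thus $n\ge1$ of these vertices have at least $n+2$ boundary lines.

Adding vertices of a continuation lowers this count by at most one, and only when both of its inputs lie in $U$. At least $n/2+2>2$ boundary lines remain. Finally, a set contained in the continuations spans a forest with all degrees three. So the diagram is admissible.

Lemma 3.3(d) now proves (6.1). Together with Lemma 3.3(a), it also shows that all the sums above converge absolutely.

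**Degeneracy.** Let $Z^+$ be the set of vertices doubly connected to $Z$ in the diagram. The paths of step 1 and the contact show that $s_i\in Z^+$. They also show that $u\in Z^+$ when the leg is not complete.

In a complete leg, $s_i$ has two edge-disjoint paths to $S_i$. In a leg ending with a fork, one path runs from $u$ through the fork. An edge-disjoint one runs from $y_i$ to $z$ and then through the fork. Each of the other two legs provides one more path from $Z$ to a terminal. Hence every error diagram is degenerate, and it is $O(\varepsilon(r)T_k)$ by Lemma 3.3(b).

**Irregular outcomes.** Mark the points $x_i$ in $Z_0$, and mark one endpoint in $Z_0$ for each bridge of the subtree leaving it. There are at least three marks. Either one of them is a terminal or there are at least four.

Join two marks by two edge-disjoint paths, and attach each further mark by two edge-disjoint paths. Call the result $Z$. Beyond each bridge, choose a tree spanning the points there. The preceding argument shows that this diagram is admissible. The paths from the marks to the terminals show that it is degenerate. This completes the proof of Proposition 6.1. ∎

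### 6.4 The vertex factor

Define $V=\sum_{w_1,w_2}\Gamma(0,w_1,w_2)$.

**Lemma 6.3.** *For all $y_0,y_1,y_2$, with $s=\min_{i\neq j}\langle y_i-y_j\rangle$,*
$$\Big|\sum_{w_0,w_1,w_2}\Gamma(w_0,w_1,w_2)\prod_i\tau(w_i-y_i)-V\sum_w\prod_i\tau(w-y_i)\Big|\lesssim\varepsilon(s)\,T_3(y_0,y_1,y_2).$$

*Proof.* By Lemma 3.2 we may assume that $s$ is large. Let $\mathsf d$ be the diameter of $\{w_0,w_1,w_2\}$. With one $w_i$ held fixed, (6.1) gives
$$\sum_{\mathsf d>s/10}|\Gamma|\lesssim s^{6-d},\qquad\sum_{\mathsf d\le s/10}\mathsf d^2|\Gamma|\lesssim s^2\varepsilon(s).\tag{6.4}$$

First consider the terms with $\mathsf d>s/10$. View $w_1w_2$ as a rung between the lines $w_0y_1$ and $w_0y_2$. It is not $s/40$-short. The proof of Lemma 3.2 bounds these terms by $O(s^{6-d}T_3)$.

For the other terms, use a smooth cutoff to write $\tau(\cdot-y_i)=f_i'+f_i''$. Here $f_i'$ is supported within $s/4$ of $y_i$, and $f_i''$ vanishes within $s/8$ of $y_i$. Products containing two factors $f'$ vanish in both sums. In any other product, we may suppose that indices $1$ and $2$ carry $f''$.

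Put $g_j(w)=(s+|w-y_j|)^{2-d}$. By Theorem 2, $f_j''$ is a smooth function plus $O(\varepsilon(s)g_j)$, and the smooth part has $m$th derivatives $O(s^{-m}g_j)$. Expand the smooth parts about $w_0$. The linear terms cancel by the reflection invariance of $\Gamma$. By (6.4),
$$\sum_{w_1,w_2:\ \mathsf d\le s/10}\Gamma(w_0,w_1,w_2)f_1''(w_1)f_2''(w_2)=Vf_1''(w_0)f_2''(w_0)+O\big(\varepsilon(s)g_1(w_0)g_2(w_0)\big).$$
Multiply by the remaining factor, which is $O(G(w_0-y_0))$, and sum over $w_0$. ∎

### 6.5 Proof of Theorem 1

We prove by induction on $k$ that
$$|\tau_k-V^{k-2}\mathcal T_k|\lesssim\varepsilon(r)T_k,\qquad r=\min_{i\neq j}\langle x_i-x_j\rangle.\tag{6.5}$$
This is trivial for $k=2$. When two points coincide, it follows from the tree-graph bound.

In Proposition 6.1, use the inductive hypothesis to replace each $\tau_{S_i}(w_i)$ by $V^{|S_i|-1}\mathcal T_{|S_i|+1}(w_i,S_i)$. An error arises only when $|S_i|\ge2$. By (6.1), it is bounded by admissible diagrams consisting of a triangle and three trees. These carry a factor $\varepsilon(\langle w_i-x\rangle\wedge r)$ for some $x\in S_i$. The vertex $w_i$ has three edge-disjoint paths to terminals other than $x$, one into each of $S_0,S_1,S_2$. So Lemma 3.3(c) bounds the error by $O(\varepsilon(r)T_k)$.

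In each remaining term, three lines $\tau(w_i-y_i)$ leave $\Gamma$. Apply Lemma 6.3 to them. The main terms add up to $V^{k-2}\mathcal T_k$. The errors are binary tree diagrams with a factor $\varepsilon(\langle y_i-y_j\rangle)$, where $y_i$ and $y_j$ are neighbors of one vertex.

- If both are terminals, the factor is $O(\varepsilon(r))$.
- If only $y_i$ is a terminal, then $y_j$ has three edge-disjoint paths to other terminals.
- If neither is a terminal, the pair has five edge-disjoint paths to distinct terminals.

In the last two cases Lemma 3.3(c) applies. This proves (6.5).

It remains to show that $V>0$. Let $X$ be the number of vertices of $\mathcal C(0)$ in $B(0,2n)\setminus B(0,n)$. By Theorem 2, $\mathbb EX\gtrsim n^2$. Kozma and Nachmias [KN] proved that $d>6$ and $\tau\asymp\langle\cdot\rangle^{2-d}$ imply $\mathbb P(\mathcal C(0)\not\subset B(0,n))\lesssim n^{-2}$. Hence $\mathbb EX^2\gtrsim n^6$.

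For $x,y$ in this annulus, $T_3(0,x,y)\lesssim n^{2-d}\langle x-y\rangle^{4-d}$. If $V\le0$, then (6.5) would give $\mathbb EX^2\lesssim n^6\varepsilon(n)$, a contradiction. Dividing (6.5) by $V^{k-2}\mathcal T_k\asymp T_k$ proves the theorem. ∎

## 7. Auxiliary Lemmas

### 7.1 Proof of Lemma 4.2

Let $p'=p_c-\delta$ run along the sequence defining $e$, and put $q_\delta=(\delta/p')Q$. We have $P_w\ge(\delta/p')P_s$ as positive operators. Hence every $g\ge0$ with $Pg=g$ satisfies
$$g\ge\sum_{n\ge0}P_s^nP_wg\ge q_\delta g.\tag{7.1}$$
By (3.3), $q_\delta1\lesssim1$.

Fix a coordinate vector $\mathbf e$, with $e^{i\theta\cdot\mathbf e}\ne1$ if $\theta\ne0$. Given $\sigma>0$ and $R\ge1$, call a state $(y,A)$ *good* if, for some $x$,
$$y\in B(x,R),\qquad A\cap B(x,R)=\varnothing,\qquad W(x,A)+W(x+\mathbf e,A)\le\sigma.$$

**Step 1: Good states are reached.** We claim that for each $\sigma$ there are $R$ and $c>0$ such that, at every state,
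$$\liminf_{\delta\to0}q_\delta1_{\rm good}\ge c\,e.\tag{7.2}$$
Attaching a vertex to a strong path gives
$$\sum_x\mathbb E^A\big[1_{v\rightsquigarrow x}\,W(x,\mathcal C(v)\setminus B(x,R))\big]\le\chi_{p'}^A(v)\sum_{b\notin B(0,R)}(\tau*\tau)(b)\,w(b).$$
The last sum tends to $0$ as $R\to\infty$. By (3.1), a similar bound holds for $W(x+\mathbf e,\cdot)$. Also $\sum_x\tau(x-v)W(x,A)<\infty$.

For $B(x,R)$ disjoint from $A\cup\{v\}$, let $C_x$ be the cluster of $v$ using only edges that do not touch this box. Let $\mathcal G_x$ be the event that, using such edges, $v$ is strongly connected to a neighbor of the box, and that
$$W(x,A\cup C_x)+W(x+\mathbf e,A\cup C_x)\le\sigma.$$
By Markov's inequality, for $R=R(\sigma)$ large,
$$\sum_x\mathbb P^A(\mathcal G_x)\ge\tfrac12\chi^A_{p'}(v)-O(1),$$
where the $O(1)$ term does not depend on $\delta$.

Independently of $\mathcal G_x$, all edges touching the box are closed with probability at least $c(R)$. In that case some bond entering the box leads to a good state in (3.8). Each bond is counted for at most $|B(0,R)|$ centers $x$. Now (3.3) gives (7.2).

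**Step 2: A Harnack inequality.** Let $g\ge0$ be bounded and satisfy the Lipschitz bound in the lemma. Suppose $x$ and $y$ lie in a box of radius $R$ that misses $A$. We claim that, as $\delta\to0$ with $x,y,A$ fixed,
$$q_\delta g(y,A)\ge c(R)\big[q_\delta g(x,\varnothing)-CW(x,A)\big]-o(1),\tag{7.3}$$
where $C$ does not depend on $R$.

Take a shortest nearest-neighbor path $\gamma$ from $y$ to $x$, and make its edges strong. This costs a factor $c(R)$. Let $C^\gamma$ be the resulting cluster of $y$ off $A$. If $x\rightsquigarrow u$ off $A$ before the change, then $y\rightsquigarrow u$ off $A$ after it.

Compare $A\cup C^\gamma$ with the original cluster $\mathcal C(x)$ in the full lattice. Every vertex of their symmetric difference is joined to $A\cup\gamma$ by an open path, possibly trivial, that uses no edge of the original cluster of $x$ off $A$. By BK and the Lipschitz bound, replacing $g(u',A\cup C^\gamma)$ by $g(u',\mathcal C(x))$ changes the sum by at most
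$$C\delta\sum_{z\in A\cup\gamma}\ \sum_{u',b}\tau(u'-x)\,\tau(b-z)\,w(b-u')=O(\delta).$$
Finally, the outcomes in which $x\rightsquigarrow u$ only through $A$ contribute at most $C\delta\chi(p')W(x,A)\lesssim W(x,A)$. This proves (7.3).

**Step 3: Conclusion.** Pass to a subsequence along which $q_\delta f(0,\varnothing)\to f_*$ and $q_\delta e(0,\varnothing)\to e_*$.

Take $\sigma=1/2$ for the moment. On good states, the Harris inequality and (4.1) give $e(y,A)\ge c(R)e(x,A)\ge c(R)/2$. So $e_*>0$ by (7.2). If $\theta=0$, subtract a multiple of $e$ from $f$ so that $f_*=0$. It suffices to show that now $f=0$.

Let $N$ be the least constant with $|f|\le Ne$, and suppose $N>0$. For $|\zeta|=1$, the function $g=Ne-\operatorname{Re}(\zeta f)$ is nonnegative and satisfies $Pg=g$. Moreover,
$$q_\delta g(x,\varnothing)\to Ne_*-\operatorname{Re}(\zeta e^{i\theta\cdot x}f_*),\qquad|f_*|\le Ne_*.$$
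Either $f_*=0$ or $e^{i\theta\cdot\mathbf e}\ne1$. So the limit is at least some $c_0>0$ at one of the points $x$, $x+\mathbf e$, where $c_0$ does not depend on $x$ or $\zeta$.

Choose $\sigma$ with $C\sigma\le c_0/2$, and choose $R$ as in Step 1. By (7.1) and (7.3), $g\ge c_1>0$ on all good states. By (7.1) and (7.2), $g\ge cc_1e$ everywhere. As $\zeta$ is arbitrary, $|f|\le(N-cc_1)e$. This contradicts the choice of $N$. ∎

### 7.2 Proof of Lemma 3.3

**Decomposition by scales.** For a placement $z$ and $j\ge0$, let $\mathcal P_j$ be the partition of the vertices generated by the relation $|z_a-z_b|<2^j$. Suppose a partition has $m$ parts containing terminals, $n$ other parts, and $E$ lines joining different parts. Give it the weight $\Omega=(d-2)E-dn$. The placements with a given sequence $(\mathcal P_j)$ contribute at most
$$C\prod_{j\ge0}2^{-\Omega(\mathcal P_j)}.\tag{7.4}$$
Indeed, a line joining different parts of $\mathcal P_j$ has length at least $2^j$. To count placements, order the vertices with the terminals first. If a free vertex first shares a part with an earlier vertex at scale $j$, it has $O(2^{dj})$ possible positions.

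For $m\ge2$, put
$$\lambda=E-m-n+1,\qquad X=2E-3n-m.$$
Connectedness gives $\lambda\ge0$. Admissibility gives $X\ge0$, since $X$ is the sum of $\deg-3$ over the parts without terminals and $\deg-1$ over the other parts. Direct calculation gives
$$\Omega=(d-4)(m-1)+2+\big[(d-6)\lambda+2X\big],\qquad n=m-2+2\lambda-X.\tag{7.5}$$
We call the bracket the *excess*. If $m=1$ and $n\ge1$, then $2E\ge3n+3$, so $\Omega\ge1$.

Let $m_j^0$ be the number of parts at scale $j$ when only the terminals are present. For a constant $c$, we have $m^0_{j+c}\le m(\mathcal P_j)\le m_j^0$. So for each $m\ge2$, the number of scales spent with $m$ terminal parts is determined up to $O(1)$. Put
$$T^\sharp=\prod_{j:\,m_j^0\ge2}2^{-(d-4)(m_j^0-1)-2}.$$

**Proof of (a).** A sequence $(\mathcal P_j)$ consists of one of finitely many chains of distinct partitions, together with their durations. The number of parts strictly decreases along a chain. By (7.5), a chain thus contains at most one partition of zero excess for each $m$. Its duration is determined up to $O(1)$ by the other durations. Those are summed geometrically in (7.4). Hence the value of $H$ is $O(T^\sharp)$.

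We next check that $T^\sharp\lesssim T_k$. Let $x_0,x_1$ be a closest pair, at distance $r_0$. We show by induction on $k$ that placements with all lines of length at least $r_0/10$ contribute $\gtrsim T^\sharp$ to $T_k$. The case $k=2$ is clear.

Take such a placement for the points other than $x_0$. Subdivide the line $yx_1$ ending at $x_1$ at a point $w$, and join $w$ to $x_0$. Require $|w-x_1|\le2r_0$, and require $w$ to be at distance at least $r_0/10$ from $x_0,x_1,y$. There are $\gtrsim\langle r_0\rangle^d$ choices, and each has $G(y-w)\gtrsim G(y-x_1)$. So the sum is multiplied by at least $c\langle r_0\rangle^{4-d}$. Adding $x_0$ multiplies $T^\sharp$ by a comparable factor. This proves (a).

**Proof of (b).** A partition with $m=k$ and zero excess has a binary tree as its quotient, with the terminal parts as leaves. A set of pairwise doubly connected vertices lies in one part. That part has either three boundary lines and no terminal, or one boundary line and one terminal. Both alternatives contradict degeneracy.

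So each of the $\log_2r+O(1)$ scales with $m=k$ has excess at least $\min\{d-6,2\}$. Equality requires $(\lambda,X)=(1,0)$ if $d=7$, requires $(\lambda,X)=(0,1)$ if $d>8$, and allows either if $d=8$. Each of these pairs determines $n$, so each occurs at most once in a chain. Summing over the durations gives $O(\varepsilon(r))$ in place of the constant in (a).

**Proof of (c).** Suppose $\langle z_a-z_b\rangle\asymp2^j<r$. The extra factor is $O(\varepsilon(r)(r/2^j)^2)$. At all but $O(1)$ of the scales between $j$ and $\log_2r$, we have $m=k$ and the vertices $a,b$ share a part. By hypothesis $X\ge2$ at these scales, so the excess is at least $4$. After absorbing $(r/2^j)^2$, these partitions still have positive excess, and the summation in (a) applies. If $\langle z_a-z_b\rangle\ge r$, use (a) directly.

**Proof of (d).** Parts without terminals have degree at least three. A set containing exactly one terminal has at least two boundary lines, and so does its complement. Thus for $m\ge2$ we have $2E\ge3n+2m$, and
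$$\Omega\ge m(d-2)+n(d-6)/2.$$
For $m=1$ and $n\ge1$, again $\Omega\ge1$. Summing as in (a) gives the bound
$$C\prod_{j:\,m_j^0\ge2}2^{-(d-2)m_j^0}\asymp G(w_0-w_1)G(w_1-w_2)G(w_2-w_0).$$
This completes the proof. ∎
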